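\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Scal}{\operatorname{R}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\slice}{M^{3}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\RN}{Reissner-Nordstr\"om }

\begin{document}
\title{The Buchdahl bound without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp bound on the compactness of static bodies in General Relativity without assuming any symmetry. If the sum of the principal pressures does not exceed the energy density, then the mass $m$ of a static, asymptotically flat configuration satisfies $2m/C<8/9$, where $C$ is the electrostatic capacitance of the region occupied by matter. For a round body, $C$ is the area radius. The result thus extends the bounds of Buchdahl and Andr\'easson to bodies of arbitrary shape, topology, and number.

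As consequences, we bound the Hawking mass of spheres enclosing the matter and find the least stress that a body behind a photon sphere must carry. We also treat charged and rotating bodies.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
The exterior of a static, spherically symmetric body of mass $m>0$, charge $Q$, and area radius $R$ is the region $\lbrace r\geq R\rbrace$ of the \RN spacetime,
\begin{align}\label{RN}
\mathfrak{g}=-N^{2}dt^{2}+N^{-2}dr^{2}+r^{2}\,\Omega,\quad N=\sqrt{1-\frac{2m}{r}+\frac{Q^{2}}{r^{2}}},
\end{align}
where $\Omega$ is the round metric on $\mathbb{S}^{2}$. For $Q=0$, this spacetime has a horizon at $r=2m$ and a photon sphere at $r=3m$.

Cederbaum and Galloway \cite{CG1,CG2} call a body \emph{very compact} if it lies behind a (sub-extremal) photon sphere. They show that such a photon sphere forces the exterior to be \eqref{RN}, so that two very compact bodies cannot be in electrostatic equilibrium. Their argument removes the bodies from the spacetime, and it concerns only bodies whose field turns out to be spherically symmetric. It leaves open how compact a general static body can be. This question decides whether a body can imitate a black hole, see \cite{CardosoPani}.

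In spherical symmetry, the answer is classical. Buchdahl \cite{Buchdahl} proved $2m/R<8/9$ for perfect fluids whose density does not increase outwards. Following work of Bondi \cite{Bondi}, Andr\'easson \cite{And1} removed the assumptions of isotropy and monotonicity. Let $\rho$ denote the energy density and $P$ the sum of the three principal pressures. He showed that if $\rho$ and the radial pressure are non-negative and $P\leq\omega\rho$ for a constant $\omega$, then
\begin{align}\label{eq:And}
\frac{2m}{R}\leq 1-\frac{1}{(1+2\omega)^{2}},
\end{align}
and that the constant is sharp. The case $\omega=1$ covers collisionless matter and gives $8/9$. The dominant energy condition implies $P\leq3\rho$ and gives $48/49$. See \cite{KS} for other energy conditions and \cite{And2} for charged bodies.

All of these proofs analyze ordinary differential equations, and we know of no counterpart of \eqref{eq:And} outside spherical symmetry. For perfect fluids with a barotropic equation of state, one may appeal to the symmetry results \cite{LMuA,MuA07}. Static elastic bodies \cite{ABS} and static clusters of collisionless particles \cite{AKR}, however, need not be spherically symmetric.

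To state a general bound, one needs a notion of size. In a static spacetime $(\R\times\slice,-N^{2}dt^{2}+g)$, we measure a compact set $K\subset\slice$ by
\begin{align}\label{def:C}
C(K):=\inf_{f}\frac{1}{4\pi}\int_{\slice}\frac{\vert\nabla f\vert^{2}}{N}\,dV,\quad
\capa(K):=\inf_{f}\frac{1}{4\pi}\int_{\slice}\vert\nabla f\vert^{2}\,dV,
\end{align}
where $f$ ranges over the smooth, compactly supported functions with $f=1$ on $K$. The first quantity is the electrostatic \emph{capacitance} of a test conductor filling $K$, and the second is the Riemannian \emph{capacity} of $K$. For a round body with exterior \eqref{RN}, one has $C(K)=R$.

In Section \ref{sec:setup}, we fix our asymptotic assumptions and record the field equations. In Section \ref{sec:proof}, we prove that \eqref{eq:And} holds for all static bodies once $R$ is read as the capacitance:

\begin{mainthm}
Let $(\slice,g,N)$ be a static system of mass $m>0$ which is vacuum outside a compact set $K$. Suppose that $P\leq\omega\rho$ for a constant $\omega>0$. Then
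\begin{align*}
\frac{2m}{C(K)}<1-\frac{1}{(1+2\omega)^{2}},\quad \frac{m}{\capa(K)}<\frac{2\omega}{1+2\omega},\quad \max_{K}N>\frac{1}{1+2\omega}.
\end{align*}
None of the three constants can be improved.
\end{mainthm}

\begin{remark}
The set $K$ may have any shape and any number of components, and $N$ need not be constant on its boundary. No matter model is specified, and no sign is imposed on $\rho$ or on the pressures.
\end{remark}

\begin{remark}
We use the positive mass theorem after a conformal change, a method introduced by Bunting and Masood-ul-Alam \cite{BMuA} and used in \cite{MuA,CG1,CG2}. If $\rho\geq0$, the estimate on $\max_{K}N$ can already be read off from their conformal factor $(1+N)/2$, in the way this factor is used for perfect fluids in \cite{BeigSimon91,Simon}. That estimate does not control the size of $K$, because it is satisfied as soon as a thin spike of matter reaches a region of low redshift. Our main task is to bound an \emph{average} of the lapse. We do so by the length-area method \cite{Ahlfors}, applied to the gravitational field lines. Our first step is a form of the weighted positive mass theorem, compare \cite{BO}.
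\end{remark}

In Section \ref{sec:compact}, we deduce that $2m_{H}/r<1-(1+2\omega)^{-2}$ for spheres enclosing the matter, with $m_{H}$ the Hawking mass and $r$ the area radius, and we return to very compact bodies. In Section \ref{sec:charged}, we extend Andr\'easson's charged inequality to equipotential bodies of any shape, and we show that Theorem \ref{thm:main} persists for rotating bodies without ergoregions if $\omega\leq1/3$. Sharpness is proved in Appendix \ref{app:sharp}.

\section{Setup and definitions}\label{sec:setup}
All manifolds, metrics, and functions are smooth. We write $\nabla$, $\diver$, $\triangle$, $\Scal$, and $dV$ for the gradient, divergence, Laplacian, scalar curvature, and volume element of $g$.

\begin{definition}\label{def:system}
A \emph{system of mass $m$} is a triple $(\slice,g,N)$ with the following properties. The Riemannian manifold $(\slice,g)$ is connected, oriented, and without boundary. It is the union of a compact set and an end diffeomorphic to the complement of a ball in $\R^{3}$. The function $N$ is positive, and in the end we have
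\begin{align}\label{AF}
g_{ij}=\left(1+\frac{2m}{r}\right)\delta_{ij}+O_{2}(r^{-2}),\quad N=1-\frac{m}{r}+O_{2}(r^{-2}).
\end{align}
Here, $r=\vert x\vert$, and $O_{k}(r^{-\tau})$ denotes a term whose derivatives of order $l\leq k$ are $O(r^{-\tau-l})$.
\end{definition}

The same constant $m$ appears in both expansions, which expresses the equality of the ADM-mass and the Komar mass. Stationary, asymptotically flat vacuum ends admit coordinates in which \eqref{AF} holds \cite{BeigSimon80}. By \eqref{AF}, both $\Scal$ and $\triangle N$ are $O(r^{-4})$ and hence integrable.

\subsection{Static systems}
We call a system \emph{static} when we regard it as the spacetime $(\R\times\slice,-N^{2}dt^{2}+g)$, with energy-momentum tensor $T$ given by the Einstein equations. The energy density is $\rho:=N^{-2}\,T(\partial_{t},\partial_{t})$, and $P$ is the trace of $T$ over the orthogonal complement of $\partial_{t}$. The system is \emph{vacuum} where $T=0$. Of the Einstein equations, we use only
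\begin{align}\label{eq:static}
\Scal=16\pi\rho,\quad \triangle N=4\pi(\rho+P)N.
\end{align}
Given $\omega>0$, we set
\begin{align}\label{def:ab}
b:=1+2\omega>1,\quad a:=\frac{1}{1+b}\in\left(0,\frac{1}{2}\right).
\end{align}
By \eqref{eq:static}, the condition $P\leq\omega\rho$ is equivalent to
\begin{align}\label{eq:EC}
\Scal\geq 8a\,\frac{\triangle N}{N}.
\end{align}

\subsection{Properties of the capacitance}
We define $C(K)$ and $\capa(K)$ by \eqref{def:C} in any system. Both are monotone under inclusion and subadditive. If $K$ is a smooth domain with connected complement, then $C(K)$ is attained by the solution of $\diver(N^{-1}\nabla f)=0$ outside $K$ with $f=1$ on $K$ and $f\to0$ at infinity, and $4\pi C(K)$ is the flux of $-N^{-1}\nabla f$. If the complement of $K$ is the region $\lbrace r>R\rbrace$ in \eqref{RN}, then $f=R/r$ and $C(K)=R$. If moreover $Q=0$, then $\capa(K)=m/(1-N(R))$.

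\section{Proof of the main theorem}\label{sec:proof}
\begin{theorem}\label{thm:main}
Let $(\slice,g,N)$ be a static system of mass $m>0$ which is vacuum outside a compact set $K$. Suppose that $P\leq\omega\rho$ for a constant $\omega>0$. Then
\begin{align}\label{eq:main}
\frac{2m}{C(K)}<1-\frac{1}{(1+2\omega)^{2}},\quad \frac{m}{\capa(K)}<\frac{2\omega}{1+2\omega},\quad \max_{K}N>\frac{1}{1+2\omega}.
\end{align}
None of the three constants can be improved.
\end{theorem}

By \eqref{eq:static}, $N$ is harmonic outside $K$. The inequalities are thus a special case of the following Riemannian statement, which we will use again in Section \ref{sec:charged}.

\begin{Prop}\label{prop}
Let $(\slice,g,N)$ be a system of mass $m>0$ satisfying \eqref{eq:EC}, with $a$ and $b$ as in \eqref{def:ab}. Let $K\subset\slice$ be compact and set
\begin{align}\label{def:U}
\U:=\frac{1}{4\pi}\int_{\slice\setminus K}\max\lbrace\triangle N,0\rbrace\,dV.
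\end{align}
Then
\begin{align}\label{eq:general}
m\leq\frac{b^{2}-1}{2b^{2}}\,C(K)+\left(1+\frac{4}{(1+b)^{2}}\right)\U.
\end{align}
If $\U=0$, then the three strict inequalities \eqref{eq:main} hold.
\end{Prop}

\begin{proof}
In Step 1, the positive mass theorem bounds a weighted Dirichlet energy by a multiple of $m$. In Step 2, we follow the gradient lines of $N$ inwards from infinity and show that lines of total flux at least $m-\U$ arrive at $K$. In Step 3, we restrict the energy of Step 1 and the energies in \eqref{def:C} to these lines. A line arriving at a small value of $N$ contributes much to the former, and a line arriving at a large value of $N$ contributes much to the latter. In Step 4, we combine the two estimates by convexity.

\subsection*{Step 1: An energy bound from the positive mass theorem}
Let $v$ solve
\begin{align}\label{eq:v}
\diver\left(N^{2a}\nabla v\right)=a(1-a)N^{2a-2}\vert\nabla N\vert^{2}\,v,\quad v\to1\text{ as }r\to\infty.
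\end{align}
With respect to the asymptotically flat metric $N^{4a}g$, this is a Schr\"odinger equation whose potential is non-negative and $O_{1}(r^{-4})$. By the standard linear theory \cite{SY,Bartnik} and the maximum principle, it has a unique solution, which is positive and satisfies
\begin{align}\label{eq:vexp}
v=1-\frac{A}{r}+O_{2}(r^{-3/2})
\end{align}
for a constant $A$. We set
\begin{align}\label{def:e}
e:=N^{2a}\vert\nabla v\vert^{2}+a(1-a)N^{2a-2}v^{2}\vert\nabla N\vert^{2}.
\end{align}
Then $e=\diver(N^{2a}v\nabla v)$, so that $\int_{\slice}e\,dV=4\pi A$.

Now let $\psi:=N^{a}v$. By \eqref{eq:v},
\begin{align*}
\triangle\psi=N^{-a}\diver\left(N^{2a}\nabla v\right)+v\,\triangle N^{a}=a\,\frac{\triangle N}{N}\,\psi.
\end{align*}
The complete, asymptotically flat metric $\widehat{g}:=\psi^{4}g$ therefore has scalar curvature
\begin{align*}
\widehat{\Scal}=\psi^{-5}\left(\Scal\psi-8\triangle\psi\right)=\psi^{-4}\left(\Scal-8a\,\frac{\triangle N}{N}\right),
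\end{align*}
which is integrable, and non-negative by \eqref{eq:EC}. The positive mass theorem \cite{SY,Witten,Bartnik} states that such a metric has non-negative ADM-mass. By \eqref{AF} and \eqref{eq:vexp}, the ADM-mass of $\widehat{g}$ is $m-2am-2A$. Hence
\begin{align}\label{eq:energy}
\frac{1}{4\pi}\int_{\slice}e\,dV\leq\left(\frac{1}{2}-a\right)m.
\end{align}

\subsection*{Step 2: Following the field lines inwards}
Since $m>0$, we have $\partial_{r}N>0$ far out in the end. We can thus choose $s_{1}<1$ such that a neighborhood of infinity, disjoint from $K$ and free of critical points of $N$, is foliated by spheres $S_{s}$, $s\in[s_{1},1)$, with $N=s$ on $S_{s}$. Let $S:=S_{s_{1}}$, let $dA$ be its area element, and let $B$ be the compact region it bounds.

On the open set $\mathcal{O}:=\lbrace\nabla N\neq0\rbrace\setminus K$, consider the vector field $X:=\nabla N/\vert\nabla N\vert^{2}$. For $p\in S$, let
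\begin{align*}
\gamma_{p}:(s_{0}(p),1)\to\mathcal{O}
\end{align*}
be the maximal integral curve of $X$ with $\gamma_{p}(s_{1})=p$. Then $N(\gamma_{p}(s))=s$. For $s<s_{1}$, the curve cannot meet $S$ again and so stays in $B$. In particular, $0<\min N\leq s_{0}(p)<s_{1}$. The function $s_{0}$ is upper semi-continuous. For every smooth function $f$,
\begin{align}\label{eq:speed}
\left\vert\frac{d}{ds}f(\gamma_{p}(s))\right\vert\leq\frac{\vert\nabla f\vert}{\vert\nabla N\vert}(\gamma_{p}(s)).
\end{align}

\begin{lemma}\label{lem:lines}
There is a Borel measure $\mu$ on $S$ with the following properties.
\begin{enumerate}
\item $m-\U\leq\mu(S)\leq m$.
\item For every Borel function $F\geq0$ on $\mathcal{O}$,
\begin{align}\label{eq:lines}
\int_{S}\int_{s_{0}(p)}^{1}F(\gamma_{p}(s))\,ds\,d\mu(p)\leq\frac{1}{4\pi}\int_{\mathcal{O}}F\,\vert\nabla N\vert^{2}\,dV.
\end{align}
\item For $\mu$-almost every $p$, the curve $\gamma_{p}(s)$ converges as $s\searrow s_{0}(p)$ to a point of $K$ at which $\nabla N\neq0$.
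\end{enumerate}
\end{lemma}

\begin{proof}
The map $\Gamma(p,s):=\gamma_{p}(s)$ is a diffeomorphism from $\lbrace(p,s):s_{0}(p)<s<1\rbrace$ onto an open subset of $\mathcal{O}$. Define $j>0$ by
\begin{align*}
\Gamma^{*}\left(\vert\nabla N\vert^{2}\,dV\right)=4\pi\,j\,dA\,ds.
\end{align*}
The Lie derivative of $\vert\nabla N\vert^{2}\,dV$ along $X$ is $\triangle N\,dV$, so that
\begin{align*}
\Gamma^{*}\left(\triangle N\,dV\right)=4\pi\,\partial_{s}j\,dA\,ds.
\end{align*}
We set $d\mu:=(\inf_{s}j)\,dA$. Then (2) follows by a change of variables.

For $s\geq s_{1}$, the integral $4\pi\int_{S}j(p,s)\,dA$ is the flux of $\nabla N$ through $S_{s}$. By \eqref{AF}, this tends to $4\pi m$ as $s\to1$. For $s_{1}\leq s<1$ and $s_{0}(p)<s'\leq s$, we have
\begin{align*}
j(p,s')\geq j(p,s)-\int_{s_{0}(p)}^{1}\max\lbrace\partial_{s}j,0\rbrace\,ds.
\end{align*}
We let $s\to1$ along a sequence for which $j(\cdot,s)$ converges in $L^{1}(S)$, which is possible because $\triangle N$ is integrable. Taking the infimum over $s'$ and integrating over $S$ then gives $\mu(S)\geq m-\U$. The bound $\mu(S)\leq m$ is immediate. This proves (1).

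Let $Z$ be the set of $p\in S$ for which $\vert\nabla N\vert$ has infimum zero along $\gamma_{p}((s_{0}(p),s_{1}])$. For $0<2\varepsilon<\min_{S}\vert\nabla N\vert$, let
\begin{align*}
B_{\varepsilon}:=B\cap\lbrace\varepsilon<\vert\nabla N\vert<2\varepsilon\rbrace,\quad F:=\frac{\vert\nabla^{2}N\vert}{\varepsilon\,\vert\nabla N\vert}\,1_{B_{\varepsilon}}.
\end{align*}
If $p\in Z$, then $\vert\nabla N\vert$ passes from $2\varepsilon$ to $\varepsilon$ along $\gamma_{p}$ inside $B$. By \eqref{eq:speed}, the integral of $F$ along $\gamma_{p}$ is then at least $1$. Thus (2) gives
\begin{align*}
\mu(Z)\leq\frac{1}{2\pi}\max_{B}\vert\nabla^{2}N\vert\,\operatorname{vol}\left(B\cap\lbrace0<\vert\nabla N\vert<2\varepsilon\rbrace\right).
\end{align*}
The right hand side tends to zero with $\varepsilon$, so $\mu(Z)=0$. If $p\notin Z$, then $\gamma_{p}$ has bounded speed on $(s_{0}(p),s_{1}]$ and converges to a point with $\nabla N\neq0$. By maximality, this point is not in $\mathcal{O}$, so it lies in $K$. This proves (3).
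\end{proof}

\subsection*{Step 3: Estimates along the field lines}
Fix $p\in S$, write $s_{0}=s_{0}(p)$, and set
\begin{align*}
\chi(s):=s^{2a}\left(\frac{1}{s+bs_{0}}-\frac{a}{s}\right).
\end{align*}
Then $\chi(s_{0})=0$ by \eqref{def:ab}, and differentiation shows that
\begin{align*}
\chi'+s^{-2a}\chi^{2}=a(1-a)s^{2a-2}.
\end{align*}
The function $y(s):=v(\gamma_{p}(s))$ is bounded and tends to $1$ as $s\to1$. It satisfies
\begin{align*}
(\chi y^{2})'=\chi'y^{2}+2\chi yy'\leq s^{2a}(y')^{2}+a(1-a)s^{2a-2}y^{2}.
\end{align*}
By \eqref{eq:speed}, the right hand side is at most $e/\vert\nabla N\vert^{2}$. Integration yields
\begin{align}\label{eq:oneline}
\frac{1}{1+bs_{0}}-a\leq\int_{s_{0}}^{1}\frac{e}{\vert\nabla N\vert^{2}}(\gamma_{p}(s))\,ds.
\end{align}
Together with \eqref{eq:lines} and \eqref{eq:energy}, this gives
\begin{align}\label{eq:first}
\int_{S}\left(\frac{1}{1+bs_{0}}-a\right)d\mu\leq\left(\frac{1}{2}-a\right)m.
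\end{align}

Next, let $f$ be admissible in \eqref{def:C}, and let $p$ be as in Lemma \ref{lem:lines} (3). Along $\gamma_{p}$, the function $f$ passes from $1$ to $0$. By \eqref{eq:speed} and the Cauchy-Schwarz inequality,
\begin{align*}
1\leq\frac{1-s_{0}^{2}}{2}\int_{s_{0}}^{1}\frac{\vert\nabla f\vert^{2}}{N\vert\nabla N\vert^{2}}\,ds,\quad
1\leq(1-s_{0})\int_{s_{0}}^{1}\frac{\vert\nabla f\vert^{2}}{\vert\nabla N\vert^{2}}\,ds.
\end{align*}
We apply \eqref{eq:lines} and take the infimum over $f$ to find
\begin{align}\label{eq:second}
C(K)\geq\int_{S}\frac{2}{1-s_{0}^{2}}\,d\mu,\quad \capa(K)\geq\int_{S}\frac{1}{1-s_{0}}\,d\mu.
\end{align}

\subsection*{Step 4: Combining the estimates}
Let $\kappa:=2b^{2}/(b^{2}-1)$ and $\beta:=8\kappa/(b^{2}-1)$. The function
\begin{align*}
s\mapsto\frac{2}{1-s^{2}}+\beta\left(\frac{1}{1+bs}-a\right)
\end{align*}
is convex on $(0,1)$ and has a critical point at $s=1/b$. Its minimum is therefore $\kappa+\beta(\frac{1}{2}-a)$. Hence \eqref{eq:first}, \eqref{eq:second}, and Lemma \ref{lem:lines} (1) imply
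\begin{align*}
C(K)+\beta\left(\frac{1}{2}-a\right)m\geq\left(\kappa+\beta\left(\frac{1}{2}-a\right)\right)(m-\U).
\end{align*}
As $\beta(\frac{1}{2}-a)=4\kappa/(1+b)^{2}$, this is \eqref{eq:general}.

Now assume that $\U=0$, so that $\mu(S)=m$. Let $\overline{s}:=m^{-1}\int_{S}s_{0}\,d\mu$. By Jensen's inequality and \eqref{eq:first},
\begin{align}\label{eq:jensen}
\frac{m}{1+b\overline{s}}\leq\int_{S}\frac{d\mu}{1+bs_{0}}\leq\frac{m}{2},
\end{align}
and thus $\overline{s}\geq1/b$.

Suppose that $\overline{s}=1/b$. Strict convexity in \eqref{eq:jensen} then forces $s_{0}=1/b$ almost everywhere, so that almost all lines run in $\lbrace N>1/b\rbrace$. By \eqref{eq:oneline} and \eqref{eq:lines}, the integral of $e/4\pi$ over this set is already at least $(\frac{1}{2}-a)m$. By \eqref{eq:energy}, $e$ vanishes on $\lbrace N<1/b\rbrace$. Since $v>0$, so does $\nabla N$. But Lemma \ref{lem:lines} (3) provides a point with $N=1/b$ and $\nabla N\neq0$, and near it there are points with $N<1/b$ and $\nabla N\neq0$. This contradiction shows that $\overline{s}>1/b$.

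Finally, Jensen's inequality in \eqref{eq:second} and Lemma \ref{lem:lines} (3) give
\begin{align*}
C(K)\geq\frac{2m}{1-\overline{s}^{2}},\quad \capa(K)\geq\frac{m}{1-\overline{s}},\quad \max_{K}N\geq\overline{s}.
\end{align*}
As $\overline{s}>1/b$, we obtain \eqref{eq:main}.
\end{proof}

Together with the examples in Appendix \ref{app:sharp}, this proves Theorem \ref{thm:main}.

\section{Hawking mass and very compact bodies}\label{sec:compact}
Theorem \ref{thm:main} also has a quasi-local form in terms of area. For a closed surface $\Sigma$ of area $4\pi r_{\Sigma}^{2}$ and mean curvature $H$, let
\begin{align*}
w_{\Sigma}:=\left(\frac{1}{16\pi}\int_{\Sigma}H^{2}\,dA\right)^{1/2},\quad m_{H}(\Sigma):=\frac{r_{\Sigma}}{2}\left(1-w_{\Sigma}^{2}\right),
\end{align*}
so that $m_{H}$ is the Hawking mass.

\begin{corollary}\label{cor:hawking}
Under the assumptions of Theorem \ref{thm:main}, let $\Sigma$ be an embedded sphere enclosing $K$ whose exterior is diffeomorphic to the complement of a ball in $\R^{3}$. Then
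\begin{align*}
\frac{2m_{H}(\Sigma)}{r_{\Sigma}}<1-\frac{1}{(1+2\omega)^{2}},\quad m<\frac{\omega}{1+2\omega}\left(1+w_{\Sigma}\right)r_{\Sigma}.
\end{align*}
Both constants are sharp.
\end{corollary}

\begin{proof}
Let $c$ be the capacity of the compact region bounded by $\Sigma$. We use two known inequalities. They hold on any asymptotically flat $3$-manifold of ADM-mass $m$ and non-negative scalar curvature that is diffeomorphic to the complement of an open ball and has boundary $\Sigma$:
\begin{align*}
\frac{m}{c}\geq1-w_{\Sigma}\quad\text{(Miao \cite{Miao})},\qquad c\leq\frac{r_{\Sigma}}{2}\left(1+w_{\Sigma}\right)\quad\text{(Bray-Miao \cite{BrayMiao})}.
\end{align*}
They apply here because the exterior of $\Sigma$ is scalar flat. Theorem \ref{thm:main} gives $m/c<2\omega/(1+2\omega)$. The first inequality then yields $w_{\Sigma}>1/(1+2\omega)$, which is the first claim, and the second inequality yields the second claim. Sharpness follows from Appendix \ref{app:sharp}.
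\end{proof}

If $\Sigma$ is a round sphere in a Schwarzschild exterior, then $m_{H}(\Sigma)=m$, and the first inequality is \eqref{eq:And}. In spherical symmetry, Andr\'easson \cite{And1} also bounds $2m_{H}/r$ on spheres \emph{inside} the matter. We do not obtain such an interior bound.

Now consider a static body that lies behind a photon sphere, with vacuum outside. By \cite{CG1}, the exterior of the photon sphere is the region $\lbrace r\geq3m\rbrace$ in Schwarzschild. Whatever the shape of the body, it therefore satisfies $C(K)\leq3m$. Unlike the existence of a photon sphere, this inequality does not force the exterior to be spherically symmetric, and it makes sense for any number of bodies. Theorem \ref{thm:main} with $1+2\omega=\sqrt{3}$ and with $\omega=3$ gives the following.

\begin{corollary}\label{cor:photon}
Let $(\slice,g,N)$ be a static system of mass $m>0$ which is vacuum outside a compact set $K$.
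\begin{enumerate}
\item If $C(K)\leq3m$, in particular if $K$ lies behind a photon sphere, then $P>\frac{1}{2}(\sqrt{3}-1)\rho$ somewhere in $K$.
\item If the dominant energy condition holds, then $C(K)>\frac{49}{48}\cdot2m$.
\end{enumerate}
\end{corollary}

A Schwarzschild horizon has $C=2m$. Static matter obeying the dominant energy condition thus stays a definite distance from black hole compactness, however it is shaped or distributed.

\section{Charged and rotating bodies}\label{sec:charged}
\subsection{Charged bodies}
A static system is \emph{electro-vacuum outside $K$} if there is an electric potential $\Phi$ on $\slice\setminus K$ with
\begin{align}\label{eq:EV}
\diver\left(\frac{\nabla\Phi}{N}\right)=0,\quad \triangle N=\frac{\vert\nabla\Phi\vert^{2}}{N},\quad \Phi=\frac{Q}{r}+O_{1}(r^{-2}).
\end{align}
The quantity $\U$ in \eqref{def:U} is then twice the energy of the exterior electric field. Here, $\rho$ and $P$ refer to the total energy-momentum tensor. An electromagnetic field has $P=\rho$, so the condition $P\leq\rho$ holds for the total tensor precisely when it holds for the matter.

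\begin{theorem}\label{thm:charged}
Let $(\slice,g,N)$ be a static system of mass $m>0$ with $P\leq\rho$ which is electro-vacuum outside a compact set $K$. Then
\begin{align}\label{eq:charged1}
m\leq\frac{4}{9}\,C(K)+\frac{5}{4}\,\U.
\end{align}
Suppose in addition that $Q^{2}\leq m^{2}$, that $K$ is a smooth domain with connected complement, and that $N$ and $\Phi$ are constant on $\partial K$. Then, with $C=C(K)$,
\begin{align}\label{eq:charged2}
\sqrt{m}\leq\frac{\sqrt{C}}{3}+\sqrt{\frac{C}{9}+\frac{Q^{2}}{3C}}.
\end{align}
\end{theorem}

For round bodies, \eqref{eq:charged2} is Andr\'easson's inequality \cite{And2}, which he showed to be sharp.

\begin{proof}
Inequality \eqref{eq:charged1} is \eqref{eq:general} with $b=3$.

For \eqref{eq:charged2}, let $u:=f/C$, with $f$ the capacitance potential of $K$. Then $u=1/C$ on $\partial K$, and $-N^{-1}\nabla u$ has flux $4\pi$. By \eqref{eq:EV}, the functions $\Phi$ and $\frac{1}{2}(1-N^{2}+\Phi^{2})$ solve the same equation as $u$. They are constant on $\partial K$ and vanish at infinity, so they are multiples of $u$. Comparing fluxes at infinity gives
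\begin{align}\label{eq:Nu}
\Phi=Qu,\quad N^{2}=1-2mu+Q^{2}u^{2}.
\end{align}
We may thus regard $N$ as a positive function of $u\in[0,1/C]$, and we set
\begin{align*}
\phi(u):=\frac{mu-(1-N)^{2}}{4u\sqrt{N}},\quad \phi(0)=\frac{m}{4}.
\end{align*}
We claim that
\begin{align}\label{eq:riccati}
-\phi'+N^{-3/2}\phi^{2}=\frac{3}{16}N^{-1/2}(N')^{2}.
\end{align}
To see this, let $\ell:=1-N$, $h:=mu-\ell^{2}$, and $\lambda:=uNN'$. By \eqref{eq:Nu}, we have $\lambda=N^{2}-1+mu$ and hence $h=\lambda+2N\ell$. Multiplied by $16u^{2}N^{5/2}$, the left hand side of \eqref{eq:riccati} becomes
\begin{align*}
2h\lambda-4N^{2}\ell^{2}-8N\ell\lambda+h^{2}=3\lambda^{2},
\end{align*}
and the right hand side becomes $3\lambda^{2}$ as well.

Let $v$ and $e$ be as in Step 1, with $a=1/4$. By the Cauchy-Schwarz inequality and \eqref{eq:riccati}, we have outside $K$
\begin{align*}
\diver\left(-\phi\,v^{2}\,\frac{\nabla u}{N}\right)\leq N^{1/2}\vert\nabla v\vert^{2}+\left(-\phi'+N^{-3/2}\phi^{2}\right)v^{2}\,\frac{\vert\nabla u\vert^{2}}{N}=e.
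\end{align*}
We integrate over $\slice\setminus K$ and use \eqref{eq:energy} to obtain
\begin{align*}
\frac{m}{4}-\frac{\phi(1/C)}{4\pi}\int_{\partial K}v^{2}\,\frac{\vert\nabla u\vert}{N}\,dA\leq\frac{m}{4}.
\end{align*}
Hence $\phi(1/C)\geq0$. With $z:=m/C$, this implies $N\geq1-\sqrt{z}$ on $\partial K$.

Since $Q^{2}\leq m^{2}$, the polynomial in \eqref{eq:Nu} is non-positive at $u=1/m$, and so $z<1$. We may therefore square the last inequality. By \eqref{eq:Nu}, the result is $3z-2\sqrt{z}\leq Q^{2}/C^{2}$, which implies \eqref{eq:charged2}.
\end{proof}

\begin{remark}
In the equipotential case, $\U=Q^{2}/C$, and \eqref{eq:charged2} reads $3m\leq2\sqrt{mC}+\U$. We have not been able to decide whether this form holds for sub-extremal bodies that are not equipotential. We do not claim that the coefficient $5/4$ in \eqref{eq:charged1} is optimal.
\end{remark}

\subsection{Rotating bodies}
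A stationary spacetime gives rise to a system in two ways, by passing to the orbit space or to a slice. In the next theorem, $\rho$ and $P$ are measured by the observers following $\partial_{t}$ in (1), and by the observers normal to the slices in (2).

\begin{theorem}\label{thm:rotating}
Let $(\slice,g,N)$ be a system of mass $m>0$, and let $\mathfrak{g}$ be a $t$-independent Lorentzian metric on $\R\times\slice$ which is vacuum outside $\R\times K$, with $K$ compact.
\begin{enumerate}
\item Suppose that $\mathfrak{g}=-N^{2}(dt+\theta)^{2}+g$ for a $1$-form $\theta$ on $\slice$, and that $P\leq\omega\rho$ with $0<\omega\leq1/3$. Then the sharp inequalities \eqref{eq:main} hold.
\item Suppose that the slices $\lbrace t=\mathrm{const}\rbrace$ are maximal, with induced metric $g$, lapse $N$, and second fundamental form $k$, and that the dominant energy condition holds. Then
\begin{align*}
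m\leq\frac{24}{49}\,C(K)+\frac{17}{64\pi}\int_{\slice\setminus K}N\vert k\vert^{2}\,dV.
\end{align*}
\end{enumerate}
\end{theorem}

\begin{proof}
In case (1), let $W:=N^{2}(d\theta)_{ij}(d\theta)^{ij}\geq0$. The reduced Einstein equations \cite{Geroch} give
\begin{align*}
\Scal=16\pi\rho-\frac{3}{4}W,\quad \frac{\triangle N}{N}=4\pi(\rho+P)-\frac{1}{4}W.
\end{align*}
Therefore
\begin{align*}
\Scal-8a\,\frac{\triangle N}{N}=\frac{16\pi}{1+\omega}(\omega\rho-P)+\frac{1-3\omega}{4(1+\omega)}\,W\geq0.
\end{align*}
Moreover, $\triangle N\leq0$ outside $K$, so that Proposition \ref{prop} applies with $\U=0$.

In case (2), the Hamiltonian constraint and the evolution equation for $\operatorname{tr}k$ read
\begin{align*}
\Scal=16\pi\rho+\vert k\vert^{2},\quad \frac{\triangle N}{N}=4\pi(\rho+P)+\vert k\vert^{2}.
\end{align*}
As $P\leq3\rho$, we have $\Scal\geq\triangle N/N$, which is \eqref{eq:EC} with $b=7$. The claim is then \eqref{eq:general}.
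\end{proof}

Neither part assumes axisymmetry. Part (2) allows ergoregions, but we do not claim that it is sharp.

\appendix
\section{Sharpness}\label{app:sharp}
As in \cite{And1}, the bounds are approached by thin spherical shells. We give a short construction.

Fix $m,R>0$ such that $n:=\sqrt{1-2m/R}$ satisfies $1/(1+2\omega)<n<1$. For small $\varepsilon>0$, let $\mathfrak{m}(r)$ be smooth and non-decreasing, with $\mathfrak{m}=0$ for $r\leq R-\varepsilon$ and $\mathfrak{m}=m$ for $r\geq R$. On $\R^{3}$, set
\begin{align*}
g:=\left(1-\frac{2\mathfrak{m}(r)}{r}\right)^{-1}dr^{2}+r^{2}\,\Omega.
\end{align*}
Then $\Scal=16\pi\rho$ with $\rho=\mathfrak{m}'/(4\pi r^{2})\geq0$. For $\vartheta\in[0,\omega]$, let $N_{\vartheta}$ be the radial solution of $\triangle N=4\pi(1+\vartheta)\rho N$ that equals $1$ near the origin, and let $\nu$ be the outward unit normal to the coordinate spheres. As $\varepsilon\to0$, we have $N_{\vartheta}\to1$ uniformly on $\lbrace r\leq R\rbrace$. By the divergence theorem,
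\begin{align}\label{eq:shell}
\left.R^{2}\,\frac{\nu(N_{\vartheta})}{N_{\vartheta}}\right\vert_{r=R}\to(1+\vartheta)\int_{0}^{m}\frac{d\mathfrak{m}}{\sqrt{1-2\mathfrak{m}/R}}=(1+\vartheta)(1-n)R.
\end{align}
For the Schwarzschild lapse of mass $m$, the left hand side of \eqref{eq:shell} equals
\begin{align*}
\frac{m}{n}=\frac{1+n}{2n}\,(1-n)R,\quad\text{where}\quad 1<\frac{1+n}{2n}<1+\omega.
\end{align*}
For small $\varepsilon$, the intermediate value theorem thus provides $\vartheta\in(0,\omega)$ for which the two values agree. A constant multiple $N$ of $N_{\vartheta}$ then equals $\sqrt{1-2m/r}$ on $\lbrace r\geq R\rbrace$.

The static system $(\R^{3},g,N)$ is smooth, has mass $m$, is vacuum outside $K:=\lbrace r\leq R\rbrace$, and satisfies $P=\vartheta\rho\leq\omega\rho$. Moreover,
\begin{align*}
\frac{2m}{C(K)}=1-n^{2},\quad \frac{m}{\capa(K)}=1-n,\quad \max_{K}N=w_{\partial K}=n.
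\end{align*}
Letting $n\searrow1/(1+2\omega)$ shows that the constants in Theorem \ref{thm:main} and Corollary \ref{cor:hawking} are optimal.

\end{document}
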